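# The Character Tables of the Almost Simple Linear and Unitary Groups in Odd Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be odd. We determine the character table of every group lying between $\mathrm{SL}_n(q)$, or $\mathrm{SU}_n(q)$, and its extension by all diagonal, field and graph automorphisms. This covers every almost simple group with socle $\mathrm{PSL}_n(q)$ or $\mathrm{PSU}_n(q)$, with no condition relating $n$, $q$ and the characteristic. The values are expressed through Green polynomials, generalised Green functions of symplectic and orthogonal groups, and Gauss sums. The scalars relating different cosets are determined.

## Introduction

### General Notations

Let $p$ be an odd prime and $k=\overline{\mathbb F}_p$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$ and write $t_A$ for the trace function of a complex $A$ with a Frobenius structure. Shifts are ignored when we speak of summands.

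Put $G=\mathrm{GL}_n(k)$ and $S=\mathrm{SL}_n(k)$. The entrywise $p$-th power $\phi$ and the transpose-inverse $\sigma$ generate a group $\Gamma\cong\mathbb Z\times\mathbb Z/2$. For $x=g\phi^j\sigma^i\in G\rtimes\Gamma$, put
$$\det x=\det g,\qquad \deg x=j,\qquad |x|=(-1)^ip^j,\qquad x(h)=xhx^{-1}.$$
A *Frobenius element* is an element $c\in S\rtimes\Gamma$ of positive degree. Its centraliser $G^c$ is $\mathrm{GL}_n(q_c)$ or $\mathrm{GU}_n(q_c)$, where $q_c=p^{\deg c}$.

For $q=p^f$ and $F=\phi^f$ or $\sigma\phi^f$, put $\mathbf A=G^F\rtimes(\Gamma/\langle F\rangle)$. Every almost simple group with socle $\mathrm{PSL}_n(q)$ or $\mathrm{PSU}_n(q)$ is a quotient of a group $H$ with $S^F\le H\le\mathbf A$.

### Linear and Unitary Groups and Their Extensions

The characters of $G^F$ were found by Green [Gr] and Lusztig–Srinivasan [LSr]. Shintani [Shi] treated the extension of $\mathrm{GL}_n(q)$ by field automorphisms. For the graph automorphism there are results of Digne–Michel [DM1] and Gow–Vinroot [GV]. Building on Waldspurger [W1], Shu [Shu] obtained the whole table of $\mathrm{GL}_n(q)\rtimes\langle\sigma\rangle$ for odd $q>n$.

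For $S^F$, Bonnafé [Bo] and Shoji [Sh3] gave algorithms assuming that the field or the characteristic is large. Shintani descent for $S$ is studied in [Sh2] for sufficiently divisible degrees and in [DM2] for prime $n$.

These results do not combine to give the table of a general $H$. An automorphism can fix a character of $S^F$ without fixing any character of $G^F$ above it. Moreover, values known up to one scalar on each coset do not determine a character of $H$.

### Twisted Characters

We therefore consider the irreducible representations $\pi$ of $G^F$ with $\pi\cong\omega\otimes(\pi\circ\gamma)$, where $\gamma$ is an automorphism and $\omega$ a linear character. An intertwiner $T$ gives a *twisted character* $g\gamma\mapsto\operatorname{tr}(\pi(g)T)$. We compute these in three steps.

1. For any two commuting Frobenius elements, Shintani descent sends twisted characters to multiples of twisted characters (Theorem 2.2).
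2. On a coset of degree zero, twisted characters are trace functions of simple perverse sheaves (Theorem 3.2), which we make explicit (Propositions 4.1 and 4.2).
3. A generalised Gelfand–Graev model fixes all the scalars simultaneously (Section 5).

**Main Theorem.** *Let $S^F\le H\le\mathbf A$. Up to conjugation by $G^F$, each irreducible character of $H$ is $\operatorname{Ind}_{H\cap I_\mu}^H(\tilde\chi_\mu\rho)$. Here $\mu$ labels a character of $G^F$, $I_\mu$ is an explicit subgroup of $\mathbf A$, and $\rho$ is a projective character of the supersolvable group $(H\cap I_\mu)/S^F$ with an explicit factor set. If $x=h^{-1}ch\in I_\mu$, with $c$ in the group $C_\mu$ of §6 and $\deg F=m\deg c$, then*
$$\tilde\chi_\mu(x)=\frac{w(c)}{e}\sum_{\omega}\tau_\xi(\det h)\,\overline{\left(\frac{\Phi_{\xi^{-1}\mu}(hFh^{-1}c^{-m})}{\mathcal W(\Phi_{\xi^{-1}\mu})}\right)}.$$
*All other entries of the character table of $H$ are Galois conjugates of entries obtained in this way.*

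The precise statement is Theorem 6.1. The sum has $e\le n$ terms, $\tau_\xi$ is a character of a cyclic group, and $w$ is a Weil character.

### Computation of the Character Table

The functions $\Phi$ are given by (4.3) and (4.5), and the numbers $\mathcal W(\Phi)$ by (5.2). As in [Shu], we regard the generalised Green functions of symplectic and orthogonal groups as known; see [L3, §24], [W2] and [Sh4]. Characteristic two is not treated, although Section 2 remains valid there.

Several ideas come from earlier work. Representations are viewed as sheaves on a Frobenius coset, acted on by convolution, in Lusztig [L7] and Deshpande [De]. The purity argument in Lemma 2.1 is modelled on [L1]. Kawanaka's representations were used to separate characters of $S^F$ by Shoji [Sh2, Sh3], and to find their stabilisers and prove extendibility by Cabanes–Späth [CS].

### Organisation of the Article

Section 1 collects known results. Sections 2 and 3 carry out the first two steps, and Section 4 computes the trace functions. Section 5 fixes the normalisation. The main theorem is proved in Section 6, and Section 7 gives two examples. In Sections 1–3, $F$ is an arbitrary Frobenius element.

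## 1. Twisted Characters

### 1.1. Parameters

Let $X$ be the divisible group of Kummer local systems on $\mathbb G_m$. We also write $\lambda\in X$ for its pullback by $\det$ to any coset of $G$. Trace functions identify $X^F=\{\lambda:\lambda^{|F|}=\lambda\}$ with $\operatorname{Irr}(G^F/S^F)$. Let $\eta\in X$ have order two.

A *parameter* is a map $\mu$ from $X$ to partitions, of total size $n$. Define $\xi\mu$ by $(\xi\mu)(\xi\lambda)=\mu(\lambda)$. We call $\mu$ *$(\omega,\gamma)$-stable* if $\mu(\omega\lambda^{|\gamma|})=\mu(\lambda)$ for all $\lambda$, and *$\gamma$-stable* if this holds with $\omega=1$. Write $\mu\ge\nu$ if, for every $\lambda$, the partition $\mu(\lambda)$ has the same size as $\nu(\lambda)$ and dominates it.

A *pair of type $\mu$* consists of a parabolic subgroup $P$ and a local system $\mathcal L$ on $P$. The Levi quotient of $P$ has one factor $\mathrm{GL}_a$ for each part $a$ of each $\mu(\lambda)$, and $\mathcal L$ is $\lambda\circ\det$ on that factor.

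Let $A_\mu$ be the character sheaf on $G$ with parameter $\mu$, one-row partitions corresponding to trivial representations of symmetric groups. It is a summand of the complex induced from any pair of type $\mu$.

### 1.2. Known Results

**(A)** The irreducible representations $\pi_\mu^F$ of $G^F$ are indexed by the $F$-stable parameters, and the character $\chi_\mu^F$ is proportional to $t_{A_\mu}$ [LSr, Sh1]. If $F$ is split and $(P,\mathcal L)$ is an $F$-stable pair of type $\nu$, then $\pi^F_\mu$ has an $\mathcal L$-eigenvector for $P^F$ exactly when $\mu\ge\nu$.

**(B)** Let $\gamma$ be a Frobenius element, $\mu$ a $\gamma$-stable parameter, and $F=\gamma^m$ with $m$ sufficiently divisible. The function $h^{-1}\gamma h\mapsto\chi_\mu^\gamma(F(h)h^{-1})$ on $G^F\gamma$ is proportional to an extension of $\chi^F_\mu$ [Shi], [Sh1, §2].

**(C)** Let $D$ be an $F$-stable component of a reductive group with identity component $S$. The trace functions of the $F$-stable character sheaves on $D$ are non-zero and pairwise orthogonal [L6, §§24, 30, 35]. The cleanness required there reduces to cuspidal unipotent pairs in connected centralisers. Since $p$ is odd, it holds by [L3, 23.1].

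**(D)** Finitely many non-isomorphic pure simple perverse sheaves have linearly independent trace functions over every sufficiently divisible extension of their field of definition. This follows from Deligne's bounds.

### 1.3. Twisted Class Functions

Let $\gamma\in S\rtimes\Gamma$ commute with $F$, and let $\omega\in X^F$. Let $\mathcal C(F,\gamma,\omega)$ be the space of functions on $G^F\gamma$ satisfying
$$\Psi(axa^{-1})=\omega(a)\Psi(x)\qquad(a\in G^F).$$
If $\mu$ is $F$-stable and $(\omega,\gamma)$-stable, there is a unitary operator $T$, unique up to a scalar, such that
$$T\pi^F_\mu(a)T^{-1}=\omega(a)\pi^F_\mu(\gamma(a)).\tag{1.1}$$
Put $\Theta_\mu(g\gamma)=\operatorname{tr}(\pi^F_\mu(g)T)$. By the Peter–Weyl decomposition, these functions form an orthonormal basis of $\mathcal C(F,\gamma,\omega)$.

Left convolution by $\chi^F_\nu$ is a non-zero multiple of the projection onto $\Theta_\nu$. So is right convolution by $\chi^F_{\omega^{-1}\nu}$.

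## 2. Shintani Descent

### 2.1. A Vanishing Lemma

Suppose a finite group acts freely on $\tilde Y$ with quotient $Y$. A representation $\rho$ of this group defines a local system $[\rho]$ on $Y$. We use the following convention. If $F$ acts compatibly and $T\rho(a)T^{-1}=\rho(F(a))$, then $[\rho]$ has an $F$-structure whose trace at the image of $\tilde y$ is
$$\operatorname{tr}(T^{-1}\rho(a)),\qquad\text{where }F(\tilde y)=a\tilde y.\tag{2.1}$$

Let $\gamma$ be a Frobenius element. The Lang covering $G\to G\gamma$, $h\mapsto h^{-1}\gamma h$, has group $G^\gamma$. It gives conjugation-equivariant local systems $V_\mu=[\pi_\mu^\gamma]$.

For complexes on cosets of non-negative degree, $*$ denotes convolution with compact supports. On trace functions it induces convolution of functions.

**Lemma 2.1.** *Let $(P,\mathcal L)$ be a pair of type $\nu$. Unless $\mu\ge\nu$, we have $\mathcal L*V_\mu=0$ and $A_\nu*V_\mu=0$.*

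*Proof.* Suppose that $K=\mathcal L*V_\mu$ is non-zero. It is $\mathcal L$-equivariant for left translation by $P$, and equivariant for conjugation by $P$. Hence it is also $\mathcal L$-equivariant for right translation.

The group $P\times P$ has finitely many orbits on $G\gamma$. Its stabilisers are intersections of two parabolic subgroups, so they are connected. Choose an orbit $O$, minimal in the closure order, with $K|_O\neq0$. The cohomology sheaves of $K|_O$ are multiples of a single rank one local system $\mathcal M$. Put $I=\mathrm{IC}(\overline O,\mathcal M^{-1})$.

The complex $K\otimes I$ is supported on $O$ and has constant cohomology sheaves there. Looking at the top degree, we find
$$0\neq R\Gamma_c(G\gamma,K\otimes I)\cong R\Gamma_c(P)\otimes R\Gamma_c(G\gamma,V_\mu\otimes I).$$

The pullback of $I$ by the Lang covering is invariant under right translation by $P$. It descends to a pure $G^\gamma$-equivariant complex $J$ on $G/P$. Now $R\Gamma_c(G\gamma,V_\mu\otimes I)$ is the multiplicity complex of one irreducible representation of $G^\gamma$ in the compactly supported cohomology of this pullback. By the Leray spectral sequence of $G\to G/P$, the multiplicity complex $M$ of the same representation in $R\Gamma(G/P,J)$ is non-zero.

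As $G/P$ is projective, $M$ is pure, so Frobenius eigenvalues in different degrees cannot cancel. There are therefore arbitrarily divisible $m$ such that, for $F=\gamma^m$,
$$\sum_{x\in G^F\gamma}t_{V_\mu}(x)t_I(x)=|P^F|\operatorname{tr}(F,M)\neq0 .$$
By (B), $t_{V_\mu}$ is proportional to $\Theta_\mu$. Also $t_I(ax)=\mathcal L(a)^{-1}t_I(x)$ for $a\in P^F$. Thus $\sum_{a\in P^F}\mathcal L(a)^{-1}\pi^F_\mu(a)\ne0$, and (A) gives $\mu\ge\nu$.

Finally, each stalk of $(\operatorname{Ind}_P^G\mathcal L)*V_\mu$ is the cohomology of a complex on $G/P$ whose stalks are stalks of $\mathcal L*V_\mu$. This gives the second assertion. ∎

### 2.2. Descent of Twisted Characters

Let $F$ and $\gamma$ be commuting Frobenius elements, and let $\omega\in X^F$. Choose $\xi\in X$ and define $\omega'$ and $N$ by
$$\xi^{1-|\gamma|}=\omega,\qquad\omega'=\xi^{|F|-1}\in X^\gamma,\qquad N=(|F|-1)(|\gamma|-1).$$
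Then $\xi^N=1$, so $\xi=[\tau_\xi]$ for the covering $t\mapsto t^N$, where $\tau_\xi$ is a character of the $N$-th roots of unity. It restricts to $\omega'$ on $\det G^\gamma$ and to $\omega^{-1}$ on $\det G^F$.

For $\Psi\in\mathcal C(\gamma,F,\omega')$, define a function on $G^F\gamma$ by
$$(\operatorname{Sh}\Psi)(h^{-1}\gamma h)=\tau_\xi(\det h)\,\overline{\Psi(hFh^{-1})}.\tag{2.2}$$
The two restrictions of $\tau_\xi$ show that this is well defined and lies in $\mathcal C(F,\gamma,\omega)$. The set of the elements $h$ involved maps onto $G^F\gamma$ with fibres of size $|G^\gamma|$, and onto $G^\gamma F$ with fibres of size $|G^F|$. So $\operatorname{Sh}$ is an antilinear isometry.

A parameter $\mu$ is $F$-stable and $(\omega,\gamma)$-stable exactly when $\xi^{-1}\mu$ is $\gamma$-stable and $(\omega',F)$-stable.

**Theorem 2.2.** *For every such $\mu$, the function $\operatorname{Sh}\Theta_{\xi^{-1}\mu}$ is proportional to $\Theta_\mu$.*

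*Proof.* Put $\mu'=\xi^{-1}\mu$ and $\tilde G=\{(h,t):t^{|F|-1}=\det h\}$. The map $(h,t)\mapsto h^{-1}\gamma h$ is a covering of $G\gamma$ with group $\{(a,t)\in\tilde G:a\in G^\gamma\}$. Since $\det(h^{-1}\gamma h)=t^N$, the representation
$$\rho(a,t)=\tau_\xi(t)\pi_{\mu'}^\gamma(a)$$
satisfies $[\rho]=\xi\otimes V_{\mu'}$.

The operator $T$ defining $\Theta_{\mu'}$ intertwines $\rho$ with $\rho\circ F$. Moreover $F(h,t)(h,t)^{-1}=(F(h)h^{-1},\det h)$. By (2.1), the trace function of $\xi\otimes V_{\mu'}$ is
$$\tau_\xi(\det h)\operatorname{tr}\big(T^{-1}\pi^\gamma_{\mu'}(F(h)h^{-1})\big)=(\operatorname{Sh}\Theta_{\mu'})(h^{-1}\gamma h).$$

By Lemma 2.1, the complex $A_\nu*(\xi\otimes V_{\mu'})\cong\xi\otimes(A_{\xi^{-1}\nu}*V_{\mu'})$ vanishes unless $\mu\ge\nu$. By (A) and §1.3, $\operatorname{Sh}\Theta_{\mu'}$ is therefore a combination of the $\Theta_\nu$ with $\nu\le\mu$. The transition matrix is triangular and unitary, hence diagonal. ∎

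## 3. Character Sheaves

Fix $\theta\in\{1,\sigma\}$ and $\omega\in X$. In this section, parameters indexing sheaves on $G\theta$ are $(\omega,\theta)$-stable. A complex $A$ on $G\theta$ is *$\omega$-equivariant* if its pullback under conjugation $G\times G\theta\to G\theta$ is $\omega\boxtimes A$. A non-zero complex has this property for at most one $\omega$.

### 3.1. Construction

Let $(P,\mathcal L)$ be a pair of type $\mu$. Consider the $P\times P$-orbits $O\subset G\theta$ carrying a rank one local system that is $\mathcal L$-equivariant on the left and $\omega^{-1}\mathcal L$-equivariant on the right. Let $I_O$ be the intersection complex of this local system.

The complex on $G\times G\theta$ with stalks $\omega_a\otimes(I_O)_{a^{-1}xa}$ descends to $G/P\times G\theta$. Its direct image $K_O$ on $G\theta$ is $\omega$-equivariant, and semisimple by the decomposition theorem. Let $\mathscr A_\mu$ be the finite set of simple summands of the $K_O$, for all pairs of type $\mu$ and all $O$.

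**Proposition 3.1.**

1. *If $\omega\in X^F$ and $A\in\mathscr A_\mu$ is $F$-stable, then $t_A$ is a combination of the $\Theta_\nu$ with $\nu\ge\mu$.*
2. *There is a unique family of pairwise non-isomorphic sheaves $A_\mu^{\theta,\omega}$ with $\mathscr A_\mu=\{A_\nu^{\theta,\omega}:\nu\ge\mu\}$.*
3. *We have $\xi\otimes A_\mu^{\theta,\omega}\cong A_{\xi\mu}^{\theta,\omega\xi^{1-|\theta|}}$. If $\omega\in X^F$ and $\mu$ is $F$-stable, then $A_\mu^{\theta,\omega}$ is $F$-stable.*

*Proof.* (1) Take the local system $V=V_{\omega^{-1}\nu}$ on $GF$. Centralisers in $G$ are connected, so $h^{-1}F(h)$ and $F(h)h^{-1}$ are $G^F$-conjugate when they lie in $G^F$. Hence $t_V(gF)=\chi^F_{\omega^{-1}\nu}(g)$. We have
$$(I_O*V)\otimes R\Gamma_c(P)\cong I_O*(\omega^{-1}\mathcal L)*V,$$
which vanishes unless $\nu\ge\mu$. When it vanishes, so does $K_O*V$, as at the end of Lemma 2.1. Now apply §1.3.

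(2) Let $F$ be a sufficiently divisible power of $\phi$, and let $E_\mu$ be the span of the $\Theta_\nu$ with $\nu\ge\mu$. The functions $t_{I_O}$ form a basis of the functions on $G^F\theta$ with the prescribed $P^F\times P^F$-equivariance. Indeed, the stabilisers are connected and contain a split maximal torus, so an orbit carries such a function exactly when it carries such a local system.

Let $\epsilon$ be the idempotent of $(P^F,\mathcal L)$. The function $g\theta\mapsto\operatorname{tr}(\pi_\nu(\epsilon)\pi_\nu(g)T)$ has the prescribed equivariance. Its $\omega$-twisted average under conjugation is $\chi_\nu(\epsilon)\chi_\nu(1)^{-1}\Theta_\nu$, which is non-zero for $\nu\ge\mu$. Together with (1), this shows that the $t_A$ with $A\in\mathscr A_\mu$ span $E_\mu$.

Apply (D) to the union of the $\mathscr A_\nu$ with $\nu\ge\mu$. It shows that $\mathscr A_\nu\subset\mathscr A_\mu$. Since $\sum_{\nu>\mu}E_\nu$ has codimension one in $E_\mu$, exactly one member of $\mathscr A_\mu$ lies in no $\mathscr A_\nu$ with $\nu>\mu$. Call it $A_\mu^{\theta,\omega}$. Its trace function has lowest term $\Theta_\mu$, so it determines $\mu$.

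(3) Tensoring by $\xi$ and pulling back by $F$ transform the sets $\mathscr A_\mu$ in the corresponding way. The assertion follows from uniqueness. ∎

### 3.2. Comparison with Twisted Characters

**Theorem 3.2.** *Let $F$ be any Frobenius element with $\omega\in X^F$, and let $\mu$ be $F$-stable. The trace function of $A_\mu^{\theta,\omega}$ is a non-zero multiple of $\Theta_\mu$.*

*Proof.* Write $A=A_\mu^{\theta,\omega}$, and let $D\subset G\theta$ be an $F$-stable coset of $S$. Up to a radicial map, scalar multiplication $\beta:\mathbb G_m\times D\to G\theta$ is a cyclic covering whose group is the group of $n$-th roots of unity. By construction,
$$\beta^*A\cong\Big(\prod_\lambda\lambda^{|\mu(\lambda)|}\Big)\boxtimes A|_D.\tag{3.1}$$
Thus $A|_D$ is semisimple and multiplicity free, and the roots of unity permute its summands transitively.

These summands are character sheaves on $D$. To see this, replace $G/P$ by the full flag variety in the construction of $K_O$, and filter $I_O$ by Bruhat cells. This gives the complexes that define character sheaves in [L6, §28].

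We first show that $t_A\ne0$. Let $B$ be a summand of $A|_D$. Then $F^*B$ is the translate of $B$ by an $n$-th root of unity. Replacing $(D,B)$ by its translate by a scalar $a$, with $a^{n(|F|-1)}=1$, changes this root by $a^{\pm(|F|-1)}$. So some $F$-stable coset carries an $F$-stable summand, and (C) gives $t_A\neq0$.

Now let $\nu>\mu$ be $F$-stable, and put $A'=A_\nu^{\theta,\omega}$. Suppose that $A|_D$ and $A'|_D$ share a summand. The first factor in (3.1) is the same for both, so $\operatorname{Hom}(\beta^*A,\beta^*A')\ne0$. Since $\beta_*\overline{\mathbb Q}_\ell=\bigoplus_{\xi^n=1}\xi$, we get $A\cong\xi\otimes A'$, hence $\mu=\xi\nu$. This is impossible, because $\sum_{\lambda,i}i\,\mu(\lambda)_i$ is invariant under translation and strictly decreasing for our order.

By (C), $t_A$ is therefore orthogonal to $t_{A'}$. The theorem follows from Proposition 3.1(1) by descending induction on $\mu$. ∎

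## 4. Computation of the Trace Functions

Let $c$ be a Frobenius element and let $\omega\in X^c$. Let $\mu$ be $c$-stable and $(\omega,\theta)$-stable. We give an explicit non-zero multiple $\Phi_\mu$ of the trace function of $A_\mu^{\theta,\omega}$.

### 4.1. Induced Functions

Let $L$ be a $c$-stable Levi subgroup. Let $\varphi$ be the trace function of an $\omega$-equivariant cuspidal local system on a $c$-stable isolated stratum $\Sigma\subset G\theta$ for $L$. Write $\mathcal I_L(\varphi)$ for the trace function of the induced complex, with its generic local system placed in degree zero.

Let $su$ be a Jordan decomposition and $K=C_G(s)^\circ$. Lusztig's formula [L6, 16.14] reads
$$\mathcal I_L(\varphi)(su)=\sum_{\substack{h\in G^c\\ h^{-1}sh\in\Sigma_{\rm ss}}}\frac{|L_h^c|}{|K^c||L^c|}\,\omega(h)\,Q^K_{L_h,\varphi_h}(u).\tag{4.1}$$
Here $\Sigma_{\rm ss}$ is the set of semisimple parts, $L_h=K\cap hLh^{-1}$, $\varphi_h(v)=\varphi(h^{-1}svh)$, and $Q$ is the generalised Green function.

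For $\omega\ne1$ one applies Lusztig's formula on each coset of $S$. The factor $\omega(h)$ appears on rewriting the sum over $S^c$ as a sum over $G^c=S^cL^c$. No condition on $q_c$ is needed.

### 4.2. The Identity Component

Let $\theta=1$, and let $d$ be the order of $\omega$. Then $n=dn_0$, and $\mu_0(\lambda^d)=\mu(\lambda)$ defines a parameter $\mu_0$ for $\mathrm{GL}_{n_0}$.

Call $g\in G$ *divisible* if the sizes of all its Jordan blocks are divisible by $d$. Dividing these sizes by $d$ gives a class $g_0$ of $\mathrm{GL}_{n_0}$. If $g\in G^c$, we regard $g_0$ as a class of the corresponding finite linear or unitary group.

Let $Y$ be the smooth irreducible variety of divisible elements having a cyclic vector $v$, and put
$$\delta(g,v)=\det(v,gv,\dots,g^{n-1}v).$$
Replacing $v$ by $a(g)v$, for a polynomial $a$, multiplies $\delta$ by $(\det a(g_0))^d$. So the equation $t^d=\delta(g,v)$ defines a cyclic covering of $Y$, and $\delta^*\omega$ descends to an $\omega$-equivariant rank one local system $\mathcal K$ on $Y$.

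The Frobenius structure of $\mathcal K$ is explicit. The map $\phi$ lifts to the covering in the obvious way. The map $\sigma$ lifts by
$$(g,v,t)\mapsto\big(\sigma(g),v^*,t^{-1}(\det g_0)^{1-n}\big),$$
where $v^*(g^iv)=0$ for $i<n-1$ and $v^*(g^{n-1}v)=1$.

With $\operatorname{Res}$ denoting the resultant of characteristic polynomials, we have
$$\delta(g\oplus g',v\oplus v')=\pm\operatorname{Res}(g_0,g_0')^{d^2}\delta(g,v)\delta(g',v').\tag{4.2}$$
Let $M=\prod\mathrm{GL}_{dn_i}$ be a Levi subgroup, and let $Y_M$ be the product of the varieties $Y$ of its factors. By (4.2), $\mathcal K$ extends from $Y\cap Y_M$ to $Y_M$, as the exterior product of the local systems $\mathcal K$ of the factors. If $M$ is $c$-stable, let $\Delta_M$ be the trace function of this extension. Its values are roots of unity.

For divisible $g\in G^c$, let $M(g)$ be the Levi subgroup attached to a decomposition into Jordan blocks of $g$. We choose it $c$-stable, and such that each power of $c$ fixing an eigenvalue fixes every factor belonging to that eigenvalue.

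**Proposition 4.1.** *One may take $\Phi_\mu(g)=0$ for non-divisible $g$, and otherwise*
$$\Phi_\mu(g)=|c|^{(d-1)b}\,\Delta_{M(g)}(g)\,\chi_{\mu_0}(g_0),\qquad b=\tfrac12\big(\dim C_{\mathrm{GL}_{n_0}}(g_0)-n_0\big).\tag{4.3}$$

*Proof. Step 1: the sheaf.* On regular semisimple classes, $A_{\mu_0}$ is a local system. Pull it back to an open subset of $Y$ by $g\mapsto g_0$ and tensor with $\mathcal K$. Let $B_\mu$ be the resulting intersection complex on $\overline Y$. We show by induction on $n_0$ that $B_\mu\cong A_\mu^{1,\omega}$.

An $\omega$-equivariant sheaf vanishes at $g$ unless $\omega$ is trivial on $C_G(g)$, that is, unless $g$ is divisible. If $n_0=1$, the divisible elements form one orbit of $\mathbb G_m\times G$, with connected stabilisers. Both sheaves have monodromy $\lambda^d\omega^{d(d-1)/2}$ under scalars, where $\mu(\lambda)=(1)$. So they agree.

Induction of a product of these cuspidal sheaves from $\mathrm{GL}_d^{n_0}$ gives an intersection complex [L2, 4.5]. By (4.2) and transitivity, the $B_\mu$ obey the same induction rules as the $A_{\mu_0}$.

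Suppose that $\mu_0$ has more than one part in total. Then $B_\mu$ is a summand of the sheaf induced from one-row sheaves of smaller rank. The induction hypothesis gives $B_\mu\in\mathscr A_\mu$, because inducing a product of complexes $K_O$ gives another such complex.

Suppose instead that $\mu_0$ is a single row $(n_0)$ with $n_0>1$. Let $\nu$ be obtained by replacing this row by $(n_0-1,1)$. Induction from $\mathrm{GL}_{n-d}\times\mathrm{GL}_d$ gives $B_\mu\oplus B_\nu$, so these are the two members of $\mathscr A_\nu$. The induced complex has a one-dimensional stalk at a regular unipotent element. This stalk belongs to $B_\mu$, so $B_\nu$ vanishes there.

On the other hand, $\Theta_\mu|_{S^c}$ is a non-zero combination of semisimple characters in one $G^c$-orbit. These are separated by the duals of the Gelfand–Graev characters of $S^c$, which are supported on regular unipotent elements [DLM1]. So $\Theta_\mu$ does not vanish identically on those elements, and $B_\mu\cong A_\mu^{1,\omega}$.

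In all cases $B_\mu\cong A^{1,\omega}_{\iota(\mu)}$ with $\iota(\mu)\ge\mu$. The map $\iota$ is injective, and only finitely many parameters dominate a given one. Hence $\iota$ is the identity.

*Step 2: factorisation.* Write $\chi_{\mu_0}=\sum a_{T,\lambda}R_T(\lambda)$ as in [LSr]. Let $L_T\cong\mathrm{GL}_d^{n_0}$ be a $c$-stable Levi subgroup whose factors are permuted like the eigenlines of $T$. By Step 1 we may take
$$\Phi_\mu=\sum a_{T,\lambda}\,\mathcal I_{L_T}(\Delta_{L_T}\lambda).\tag{4.4}$$

The generalised Springer correspondence in this series sends a partition $\rho$ to the class $d\rho$ [LSp]. The Gram matrix of the generalised Green functions is $q_c^{-(d-1)n_0}$ times that of the Green functions of $\mathrm{GL}_{n_0}$. The triangular factorisation of this matrix is unique [L3, §24]. So the two families of functions differ by a factor depending only on the unipotent element; compare [DLM2]. The same holds in centralisers of semisimple elements.

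The double cosets $K^chL_T^c$ in (4.1) correspond to the elements of $T^c$ conjugate to the semisimple part of $g_0$. Comparison with the Deligne–Lusztig character formula gives
$$\Phi_\mu(g)=\Delta(g)\chi_{\mu_0}(g_0),$$
where $\Delta$ is the trace function of $\mathrm{IC}(\overline Y,\mathcal K)$. Since $|C_G(g)^c|=q_c^{(d-1)\dim C(g_0)}|C(g_0)^c|$, the diagonal terms of the factorisation give $|\Delta(g)|=q_c^{(d-1)b}$. By [L3, §24], the stalk at $g$ is a line in even degree, and
$$\Delta(g)=\zeta\,|c|^{(d-1)b}\Delta_{M(g)}(g)$$
for a root of unity $\zeta$.

*Step 3: $\zeta=1$.* Replace $c$ by $c^j$, with $j\equiv1$ modulo a sufficiently divisible integer. This preserves $\zeta$ and the condition on $M(g)$. By Zsigmondy's theorem, we may thus assume that $|c|-1$ has a prime divisor $r$ exceeding $n$ and the order of $\zeta$.

Choose a $c$-fixed $t$ in the centre of $M(g)$ with $t^r=1$ and $tg\in Y$. Then $\Delta(tg)=\Delta_{M(g)}(g)$.

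By Theorem 3.2, $a\Delta$ is a twisted character for some scalar $a$, and we may take its operator $T$ of finite order. Evaluation on $Y$ shows that $a$ is a cyclotomic integer. Taking norms gives $a\bar a=q_c^{(d-1)n_0}$. So $a$ is a unit at the primes above $r$.

The operator $\pi(t)$ commutes with $\pi(g)T$, and its $r$-th power is $1$. Therefore $a\Delta(tg)\equiv a\Delta(g)$ modulo a prime above $r$. Since $|c|\equiv1\pmod r$, we get $\zeta\equiv1$, and so $\zeta=1$. ∎

### 4.3. The Outer Component

Let $\theta=\sigma$. Following [Shu], let $\sigma_*\in G\sigma$ be defined by the antidiagonal form, alternating for even $n$ and symmetric for odd $n$. After conjugation, $c$ acts as $\phi^j$ or $\sigma_*\phi^j$.

Choose $\xi$ with $\xi^2=\omega$. Let $N_+$ and $N_-$ be the 2-weights of $\mu(\xi)$ and $\mu(\xi\eta)$, and let $n-2N$ be the total size of their 2-cores. We attach the following data to $\mu$.

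* The $\sigma_*$-stable standard Levi subgroup $L=T\times\mathrm{GL}_{n-2N}$, where $T=\mathbb G_m^{2N}$.
* The cuspidal local system $\mathcal E$ on $\mathrm{GL}_{n-2N}\sigma_*$ associated with the two 2-cores in [Shu, §9.4]. It has rank one and lives on a single class.
* A Kummer local system $\mathcal L$ on $T$ with entries $\lambda$ and $\omega\lambda^{-1}$ in opposite positions. The unordered pair $\{\lambda,\omega\lambda^{-1}\}$ occurs $|\mu(\lambda)|$ times if $\lambda^2\ne\omega$. It occurs $N_+$ times for $\lambda=\xi$ and $N_-$ times for $\lambda=\xi\eta$.
* An irreducible character $E$ of the stabiliser
$$W_{\mathcal L}=W(B_{N_+})\times W(B_{N_-})\times\prod_{\{\lambda,\omega\lambda^{-1}\},\ \lambda^2\ne\omega}\mathfrak S_{|\mu(\lambda)|}\ \subset\ W(B_N).$$
It is given by the two 2-quotients, ordered as in [Shu, §9.4], and by the partitions $\mu(\lambda)$.

The elements $v\in W(B_N)$ such that $vc$ fixes $\mathcal L$ form a coset $W_{\mathcal L,c}$ of $W_{\mathcal L}$. For each of them, twist $L$ by an element of $(G^{\sigma_*})^\circ$ to obtain $L_v\cong T_v\times\mathrm{GL}_{n-2N}$. Let $\lambda_v$ be the character of $T_v^c$ defined by $\mathcal L$, and put
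$$\varphi_v((t,g)\sigma_*)=\lambda_v(t)\,t_{\xi\otimes\mathcal E}(g\sigma_*).$$

**Proposition 4.2.** *The local system $\xi\otimes\mathcal E$ is $c$-stable, and $E$ is stable under the elements $vc$. For any extension $\tilde E$ of $E$ to their coset, one may take*
$$\Phi_\mu=\frac1{|W_{\mathcal L}|}\sum_{v\in W_{\mathcal L,c}}\tilde E(vc)\,\mathcal I_{L_v}(\varphi_v).\tag{4.5}$$

*Proof.* Choose representatives of $W(B_N)$ in $(G^{\sigma_*})^\circ$ that act on the middle block by $1$ for even $n$, and by $\pm1$ for odd $n$. Let those fixing $\mathcal L$ act as the identity on $\mathcal E$ and on the stalk $\mathcal L_1$. This defines an action of $W_{\mathcal L}$ on the complex induced from $\mathcal L\boxtimes(\xi\otimes\mathcal E)$. Let $B_\mu$ be the simple summand attached to $E$.

Suppose first that $\xi=1$, and take a sufficiently divisible power of $\phi$. The main theorem of [Shu] says that $\Theta_\mu$ is proportional to (4.5), with Lusztig induction in place of $\mathcal I$. Over large fields the two inductions agree up to a sign independent of $v$ [L4], [Shu, §8]. Hence $t_{B_\mu}$ is proportional to $\Theta_\mu$. By Theorem 3.2 and (D), $B_\mu\cong A_\mu^{\sigma,1}$. Tensoring by $\xi$ gives $B_\mu\cong A_\mu^{\sigma,\omega}$ in general.

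This isomorphism is independent of any rational structure, so we may return to the given $c$. Apply Proposition 3.1(3) to the parameter formed by the two cores. It shows that $\xi\otimes\mathcal E$ is $c$-stable, even when $c$ exchanges $\xi$ and $\xi\eta$. Applied to $\mu$, it shows that $E$ is stable.

Let each $vc$ act as the identity on $\mathcal L_1$ and by one fixed Frobenius structure on $\xi\otimes\mathcal E$. This is compatible with the action of $W_{\mathcal L}$, and the resulting trace function on $L_v\sigma_*$ is $\varphi_v$. Projecting onto $E$ gives (4.5), as in [L6, §21]. ∎

## 5. Normalisation

From now on $F=\phi^f$ or $\sigma\phi^f$. Fix an $F$-stable parameter $\mu$, and put $\pi=\pi_\mu^F$.

### 5.1. Generalised Gelfand–Graev Models

Let $\Lambda=\sum_\lambda\mu(\lambda)^t$, the transposed partitions being added part by part. Divide $k^n$ into blocks of sizes $\Lambda_i$. Grade $\mathfrak g=\mathfrak{gl}_n$ by giving the basis of a block of size $r$ the weights $r-1,r-3,\dots,1-r$. Put $U_j=1+\mathfrak g_{\ge j}$. Let $y\in\mathfrak g_{-2}$ have ones on the subdiagonal of each block.

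Let $J\in S$ be block diagonal, each block being antidiagonal with entries $1,-1,1,\dots$. The abelian group $C=\langle\phi,J\sigma\rangle$ preserves the grading and $y$. It maps onto $\Gamma$, with kernel generated by $z=(J\sigma)^2$. The element $z\in S$ acts on a block of size $r$ by $(-1)^{r-1}$, and on $\mathfrak g_j$ by $(-1)^j$. By Lang's theorem, we may conjugate all these data by an element of $S$ so that $F\in C$.

The map $l(u)=\operatorname{tr}(y(u-1))$ is a homomorphism $U_2\to k$, and $l(c(u))=l(u)^{p^{\deg c}}$ for $c\in C$. Fix a non-trivial character $\psi$ of $\mathbb F_p$. For a Frobenius element $c\in C$, let $\psi_c$ denote both $\psi\circ\operatorname{Tr}_{\mathbb F_{q_c}/\mathbb F_p}$ and its composite with $l$ on $U_2^c$.

Kawanaka proved that $\pi$ occurs exactly once in the generalised Gelfand–Graev representation of type $\Lambda$ [Ka, §3.2]; see also [CS, Ta]. Equivalently, the $\psi_F$-eigenspace $\pi^\psi$ of $U_2^F$ in $\pi$ is the irreducible Heisenberg representation of $U_1^F$.

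The group $C$ commutes with $z$, which acts as $-1$ on $U_1/U_2$. So $C$ acts on the Heisenberg group through the symplectic group of $\mathfrak g_1^F$ over $\mathbb F_p$. The Weil representation then makes $C/\langle F\rangle$ act on $\pi^\psi$. The action of $z$ differs from $\pi(z)$ by a sign, which we remove by multiplying by a linear character of $C/\langle F\rangle$.

Let $w$ be the character of the resulting action. The Weil character vanishes nowhere and is given explicitly in [Ge]. If $\mathfrak g_1=0$, then $w$ is linear.

### 5.2. The Normalising Constant

Let $c\in C$ be a Frobenius element, let $s\in\langle J\sigma\rangle$, and put $K=C_G(s)^\circ$. For a twisted class function $\Phi$ on $G^cs$, define
$$\mathcal W(\Phi)=\frac1{|U_2^c|}\sum_{u\in U_2^c}\overline{\psi_c(u)}\,\Phi(us)=\frac1{|U_2^c\cap K|}\sum_{u\in U_2^c\cap K}\overline{\psi_c(u)}\,\Phi(su).\tag{5.1}$$
The second equality holds because $s$ has order prime to $p$. Indeed, $(a,u)\mapsto ausa^{-1}$ maps $U_2^c\times(U_2^c\cap K)$ onto $U_2^cs$ with fibres of constant size.

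By (4.1), (4.4) and (4.5), the function $u\mapsto\Phi_\nu(su)$ is an explicit combination of generalised Green functions $Q=Q^K_{M,\varphi}$. So it suffices to evaluate the last average on each $Q$. This is Lusztig's formula for generalised Gelfand–Graev characters [L5, §§6–7], extended to small characteristic in [Ta]. We recall it in our normalisation.

Transfer functions to $\mathfrak k=\operatorname{Lie}K$ by the Cayley map $u\mapsto2(u-1)(u+1)^{-1}$. Let $O$ be the cuspidal class of $M$, and let $\mathfrak m'$ be the derived algebra of $\operatorname{Lie}M$. Define $\mathbf g$ by
$$\sum_{x\in\mathfrak m'^c}\psi_c(-\operatorname{tr}xx')\,\varphi(x)=\mathbf g\,q_c^{\dim\mathfrak m'/2}\,\varphi(x').$$
Scale $\varphi$ so that its non-zero values are roots of unity. Then $Q(y)$ is a sum of Frobenius eigenvalues $\zeta q_c^j$, with $\zeta$ a root of unity. Let $Q^*(y)$ be the corresponding sum of the $\zeta q_c^{-j}$. Writing $\varepsilon_K$ for the sign $(-1)^{\mathbb F_{q_c}\text{-rank}}$, we have
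$$\mathcal W(Q)=\varepsilon_K\varepsilon_M\,\mathbf g\,q_c^{\,b}\,Q^*(y),\qquad b=\frac{\dim K+\dim Z_M}2-\dim M+\dim O-\dim\mathfrak k_{\ge2}.\tag{5.2}$$

We indicate how the exponent arises. By [Le], the Fourier transform of $Q$ is $\varepsilon_K\varepsilon_M\mathbf g\,q_c^{(\dim K-\dim Z_M)/2}$ times the trace function of the complex induced from $1_{\operatorname{Lie}Z_M}\boxtimes\varphi$. The number $\mathcal W(Q)$ is $q_c^{-\dim K}$ times the sum of this transform over $y+\mathfrak k^c_{\ge-1}$. This slice is transverse to the orbits and contracts to $y$. By Verdier duality, the trace function sums over it to $q_c^{\,a}Q^*(y)$, where
$$a=\dim K-\dim M+\dim O+\dim Z_M-\dim\mathfrak k_{\ge2}.$$

If $s\in G$ and the twist has order $d$, one works in the étale cover $\{(g,t):\det g=t^d\}$ of $K$. This cover has the same Lie algebra, and $p\nmid d$, so the hypotheses of [Le] hold. No lower bound on $q_c$ is needed, because both sides of (5.2) satisfy linear recurrences along the powers $c^{1+jN}$ for suitable $N$.

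The constant $\mathbf g$ is a normalised product of Gauss sums. In type $A$ this follows from (5.2) with $K=M$, and for symplectic and orthogonal groups it is computed in [W2].

Formula (5.2) also determines the sign removed in §5.1. Indeed, $\operatorname{tr}(\pi(z)\mid\pi^\psi)=\mathcal W(\chi_\mu^F)$ with $c=F$ and $s=z$.

## 6. The Formula

For $c\in C$, let $\Omega(c)$ be the set of $\omega\in X^F$ for which $\mu$ is $(\omega,c)$-stable. It is either empty or a coset of the group $\Omega(1)$. Put
$$e=|\Omega(1)|,\qquad G_\mu=\bigcap_{\omega\in\Omega(1)}\ker\omega,\qquad C_\mu=\{c:\Omega(c)\ne\emptyset\},\qquad I_\mu=G_\mu C_\mu/\langle F\rangle .$$
For $c\in C_\mu$, all members of $\Omega(c)$ have the same restriction $\omega_c$ to $G_\mu$. Define a factor set on $I_\mu/S^F$ by
$$\alpha(gc,g'c')=\omega_c(g').$$

The restriction of $\pi$ to $S^F$ is the sum of $e$ distinct irreducible representations, each with stabiliser $G_\mu$ in $G^F$. Since $\pi^\psi$ is irreducible under $U_1^F\subset S^F$, exactly one of them contains it. Call this one $V_0$, and its character $\chi_0$.

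**Theorem 6.1.**

1. *The stabiliser of $\chi_0$ in $\mathbf A$ is $I_\mu$. The representation $V_0$ extends to a projective representation of $I_\mu$ with factor set $\alpha$, whose character $\tilde\chi_\mu$ is given in (2).*

2. *Let $c\in C_\mu$ be a Frobenius element with $\deg F=m\deg c$, and put $s=Fc^{-m}$. Let $x\in G_\mu c$, and write $x=h^{-1}ch$ with $h\in G$. For each $\omega\in\Omega(c)$ choose $\xi$ with $\xi^{1-|c|}=\omega$. Let $\Phi_{\xi^{-1}\mu}$ be the function on $G^cs$ given by (4.3) or (4.5), for the twist $\xi^{|F|-1}$. Then $\mathcal W(\Phi_{\xi^{-1}\mu})\neq0$, and*
$$\tilde\chi_\mu(x)=\frac{w(c)}{e}\sum_{\omega\in\Omega(c)}\tau_\xi(\det h)\,\overline{\left(\frac{\Phi_{\xi^{-1}\mu}(hFh^{-1}c^{-m})}{\mathcal W(\Phi_{\xi^{-1}\mu})}\right)}.\tag{6.1}$$

3. *Let $S^F\le H\le\mathbf A$. The map $\rho\mapsto\operatorname{Ind}_{H\cap I_\mu}^H(\tilde\chi_\mu\rho)$ is a bijection from the irreducible $\alpha^{-1}$-projective characters of $(H\cap I_\mu)/S^F$ onto the irreducible characters of $H$ above $\chi_0$. Varying $\mu$ and conjugating the construction by $G^F$ gives all irreducible characters of $H$. Formula (6.1) determines all their values.*

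*Proof.* (1) For $\omega\in\Omega(c)$, an operator satisfying (1.1) with $\gamma=c$ preserves $\pi^\psi$. By Schur's lemma, it acts there as a multiple of the operator assigned to $c$ in §5.1. Let $T_{\omega,c}$ be the one for which this multiple is $1$. By uniqueness,
$$T_{\omega,c}T_{\omega',c'}=T_{\omega'\omega^{|c'|},\,cc'},\qquad T_{1,z}=\pi(z),\qquad T_{1,F}=1.\tag{6.2}$$

Each $T_{\omega,c}$ permutes the $S^F$-constituents and preserves $\pi^\psi$, so it preserves $V_0$. Thus $I_\mu$ fixes $\chi_0$. Conversely, suppose that $gc$ fixes $\chi_0$. Then $\pi$ and $\pi\circ c$ have a common $S^F$-constituent, so they differ by a linear character. Hence $c\in C_\mu$, and then $g\in G_\mu$.

For $\omega\in\Omega(1)$, the operator $T_{\omega,1}$ acts on $\pi(g)V_0$ by $\omega(g)$. So $e^{-1}\sum_{\omega\in\Omega(1)}T_{\omega,1}$ is the projection onto $V_0$. By (6.2), the operator
$$\mathcal P(gc)=\pi(g)T_{\omega,c}|_{V_0}\qquad(\omega\in\Omega(c))$$
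depends only on $gc\in I_\mu$. By (1.1), $\mathcal P$ has factor set $\alpha$.

(2) Put $\Theta^\omega(gc)=\operatorname{tr}(\pi(g)T_{\omega,c})$. The formula for the projection gives
$$\tilde\chi_\mu(x)=\frac1e\sum_{\omega\in\Omega(c)}\Theta^\omega(x).$$
The normalisation of $T_{\omega,c}$ gives
$$\frac1{|U_2^F|}\sum_{u\in U_2^F}\overline{\psi_F(u)}\,\Theta^\omega(uc)=w(c).\tag{6.3}$$

Multiplication by $c^{-m}$ identifies $G^cF$ with $G^cs$, and $s$ has degree zero. Put $\Phi=\Phi_{\xi^{-1}\mu}$. By Theorems 2.2 and 3.2, $\Theta^\omega=a\operatorname{Sh}\Phi$ for some scalar $a$.

To find $a$, write $uc=h^{-1}ch$ with $h\in U_2$. Then $\det h=1$, and $hFh^{-1}=u'F$ with $u'=hF(h)^{-1}\in U_2^c$. We have
$$l(u)=l(h)^{q_c}-l(h),\qquad \operatorname{Tr}_{\mathbb F_q/\mathbb F_{q_c}}l(u)=l(h)^q-l(h)=-l(u').$$
So $\psi_F(u)=\overline{\psi_c(u')}$. The maps $h\mapsto u$ and $h\mapsto u'$ are onto $U_2^F$ and $U_2^c$, with fibres of constant size. Hence (6.3) becomes $a\,\overline{\mathcal W(\Phi)}=w(c)$. Since $w(c)\ne0$, this proves (6.1).

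(3) The bijection is Clifford's theorem applied to (1). Every irreducible character of $S^F$ is $G^F$-conjugate to some $\chi_0$, so all characters of $H$ are obtained.

The group $\Gamma/\langle F\rangle$ is abelian, so induction involves only elements with the same image in it. Thus (6.1) gives all character values at elements of $H$ whose degree is congruent modulo $f$ to a positive divisor of $f$. Every element of $H$ is $x^j$ with $x$ of this kind and $j$ prime to $|H|$. The value at $x^j$ is obtained from the value at $x$ by the Galois automorphism raising $|H|$-th roots of unity to the $j$-th power. ∎

**Remark 6.2.** If $\deg c=0$, descent is unnecessary. Theorem 3.2 and (6.3) give $\Theta^\omega=w(c)\Phi_\mu/\mathcal W(\Phi_\mu)$, where $\Phi_\mu$ is computed on $G^Fc$ with twist $\omega$.

## 7. Examples

### 7.1. A Field Automorphism

Let $S^F=\mathrm{SL}_2(q_0^2)$ and $\mu(1)=\mu(\eta)=(1)$. Then $e=2$, and $\chi_0$ has degree $(q_0^2+1)/2$. Let $c$ be the $q_0$-th power map. We may take $w(c)=1$, and $\Omega(c)=\{1,\eta\}$.

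For $\omega=1$, the parameter $\xi^{-1}\mu$ gives a character of $\mathrm{GL}_2(q_0)$ of degree $q_0+1$. For $\omega=\eta$ we have $\xi^{q_0}=\xi\eta$, and it gives a cuspidal character of degree $q_0-1$. Both are generic, so $\mathcal W=1$ in both cases. Therefore
$$\tilde\chi_\mu(c)=\tfrac12\big((q_0+1)+(q_0-1)\big)=q_0 .$$
For $q_0=3$, this is the value $3$ of the standard character of $\mathfrak S_6$ at a transposition.

### 7.2. A Graph Automorphism

Let $n=4$, and put $\varepsilon=1$ in the linear case and $\varepsilon=-1$ in the unitary case. Take $\mu(1)=\mu(\eta)=(2)$. Then $\chi_0$ has degree $\frac12(q^2+1)(q^2+\varepsilon q+1)$, we have $\Lambda=(2,2)$, and we may take $w=1$.

For $c=J\sigma$ the centraliser is $K=\mathrm{Sp}_4$. Its Green functions at $y$ are
$$Q_v(y)=1+q\big(\mathrm{refl}(v)+\kappa\,\chi'(v)\big),\qquad\kappa=(-1)^{(q-1)/2}.$$
Here $\mathrm{refl}$ is the reflection character of $W(B_2)$, and $\chi'$ is the linear character equal to $1$ on a transposition and $-1$ on a sign change. We apply Remark 6.2 and (5.2).

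* For $\omega=1$ we have $W_{\mathcal L}=W(B_1)^2$. Then $\Phi_\mu(c)=q^2+1$ and $\mathcal W(\Phi_\mu)=\kappa$.
* For $\omega=\eta$ we have $W_{\mathcal L}=\mathfrak S_2$ and $W_{\mathcal L,F}=\varepsilon\mathfrak S_2$. Then $\Phi_\mu(c)=(1+\varepsilon q)(q^2+1)$ and $\mathcal W(\Phi_\mu)=\varepsilon$.

Hence
$$\tilde\chi_\mu(J\sigma)=\tfrac12(q^2+1)\big(q+\varepsilon+(-1)^{(q-1)/2}\big).$$
For $\mathrm{SU}_4(3)$ this gives the value $5$ for a character of degree $35$. The opposite relative sign of the two terms would give $15$, so the normalisation of Section 5 is needed to obtain the table.
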